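# Sums of $N$ cosines with $N^{o(1)}$ zeros

Claude

*Autonomous unpublished manuscript*

**Abstract.** Littlewood asked for the least number $Z(N)$ of real zeros, in a period, of a sum of $N$ cosines with distinct integer frequencies. The best known bounds were $(\log\log N)^{1-o(1)}\le Z(N)\ll (N\log N)^{2/3}$. We prove
$$(\log N)^{1/3-o(1)}\le Z(N)\le \exp\big(C\sqrt{\log N\log\log N}\big).$$
In particular, $Z(N)$ grows more slowly than every power of $N$. We also construct reciprocal Littlewood polynomials of every degree $N$ with only $N^{o(1)}$ zeros on the unit circle.

## 1. Introduction

For a finite set $A\subset\mathbb Z$ put $f_A(t)=\sum_{n\in A}\cos 2\pi nt$. Let $Z(N)$ be the least number of zeros of $f_A$ in $[0,1)$ over all $A$ with $|A|=N$. Littlewood [14, Problem 22] asked for $Z(N)$ and suggested "possibly $N-1$, or not much less".

Borwein, Erdélyi, Ferguson and Lockhart [5] disproved this by showing $Z(N)\ll N^{5/6}\log N$. Konyagin [13] and, independently, Juškevičius and Sahasrabudhe [11] improved this to
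$$Z(N)\ll (N\log N)^{2/3}.$$
That $Z(N)\to\infty$ was proved by Erdélyi [8] and by Sahasrabudhe [16], who obtained a power of $\log\log\log N$; see also [9]. The best lower bound was Bedert's [3]:
$$Z(N)\gg \log\log N/\log\log\log N.$$

A *Littlewood polynomial* has all its coefficients in $\{\pm1\}$. It is *reciprocal* if its coefficient sequence is a palindrome. Borwein, Erdélyi and Littmann [6] asked for the least number $Z_{\mathcal L}(N)$ of zeros of modulus 1 of a reciprocal Littlewood polynomial of degree $N$. Bedert [2] proved that $Z_{\mathcal L}(N)\to\infty$.

These results leave open whether $Z(N)$ and $Z_{\mathcal L}(N)$ grow like a power of $N$. We show that neither does.

**Theorem 1.** *There is an absolute constant $C$ such that, for every $N\ge3$, each of the following exists with at most $\exp(C\sqrt{\log N\log\log N})$ zeros, counted with multiplicity:*

* *(a) a sum $f_A$ with $A\subset\{1,\dots,2N\}$ and $|A|=N$ (zeros in $[0,1)$);*
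* *(b) a cosine polynomial $\sum_{n=0}^N\pm\cos2\pi nt$ (zeros in $[0,1)$);*
* *(c) a reciprocal Littlewood polynomial of degree $N$ (zeros on the unit circle).*

We also improve the lower bound in Littlewood's problem by an exponential.

**Theorem 2.** *If $A\subset\mathbb Z$ and $|A|=N$ is sufficiently large, then $f_A$ changes sign at least $c(\log N)^{1/3}(\log\log N)^{-2/3}$ times in a period, where $c>0$ is absolute.*

The true order of $Z(N)$ remains open. The proof of Theorem 2 uses nonnegativity of the coefficients, so it gives no lower bound for $Z_{\mathcal L}(N)$.

**Idea of the construction.** As in [5], we seek a polynomial that exceeds the envelope $1/|\sin\pi t|$ of the Dirichlet kernels outside a small set. Here that set must have measure $N^{-1+o(1)}$. So the polynomial must change sign rarely, and when it does, it must jump across zero almost as fast as its degree allows.

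We begin with a *core*, which on each dyadic range of the variable is essentially a product of ten random factors. We cover the set where the core is small by step functions, called *patches*, which dominate the core there. We then round the Fourier coefficients of the patches to $\pm1$.

The difficulty is that the rounding error must be smaller than the core off the patches. The product structure makes this possible: the small values of a product can be covered by sets that each ignore two of the factors, and such sets are much cheaper to patch. In suitable units and up to logarithms, the patches have height $\varepsilon$, the core is at least $\varepsilon^{4/3}$ off the patches, and the rounding error is $\varepsilon^{11/8}$.

The plan of correcting a polynomial on its bad set using separate frequencies appears in the construction of flat Littlewood polynomials [1]. The idea that a sparse integer polynomial can imitate a jump over very many scales was suggested by the work of Belov and Konyagin [4] on nonnegative polynomials with integer coefficients.

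**Notation.** We write $e(x)=e^{2\pi ix}$ and $\widehat E(\lambda)=\int E(x)e(-\lambda x)\,dx$. The distance from $x$ to $\mathbb Z$ is $\|x\|$. Constants implied by $O$ and $\ll$ are absolute.

## 2. Reduction of Theorem 1

**Proposition 3.** *For all large $N$ there are signs $a_n=a_{-n}\in\{\pm1\}$ and a set $\mathcal E\subset\mathbb R/\mathbb Z$ such that $f(t)=\sum_{|n|\le N}a_ne(nt)$ satisfies*
$$|\sin(\pi t)f(t)|\ge10\qquad(t\notin\mathcal E),$$
*and $\mathcal E$ is a union of $W\le\exp(C\sqrt{\log N\log\log N})$ closed arcs of length $1/N$.*

*Proof of Theorem 1, assuming Proposition 3.* We may assume that $N$ is large.

Let $F$ be an exponential sum with $O(N)$ terms, bounded coefficients and real frequencies of size $O(N)$. Suppose that $|F|\ge1$ on $\mathbb R$ outside a 1-periodic set made of $O(W)$ closed intervals of length $1/N$ per period. We claim that $F$ has $O(W\log N)$ zeros in $[0,1)$.

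Indeed, $|F(z)|\ll N\exp(O(N|\operatorname{Im}z|))$. A component of the exceptional set is an interval, of length $\ell$ say, and $|F|\ge1$ at its endpoints. Jensen's formula on the disc of radius $3\ell$ about an endpoint shows that the component contains $O(N\ell+\log N)$ zeros. Summing over components proves the claim. We apply it to each of the three parts.

(a) Let $A_0=\{1\le n\le N:a_n=1\}$, $N^*=2N-|A_0|$ and $A=A_0\cup\{N+1,\dots,N^*\}$. Then $|A|=N$. With $D_m(t)=\sum_{|n|\le m}e(nt)$,
$$4f_A=f+2D_{N^*}-D_N-1-a_0.$$
Since $|\sin(\pi t)D_m(t)|\le1$, we have $|4f_A|\ge5$ off $\mathcal E$.

(b) We have $2\sum_{n=0}^Na_n\cos2\pi nt=f+a_0$, which has modulus at least 9 off $\mathcal E$.

(c) For degree $2N$ take $\sum a_nz^{n+N}$. The functions
$$2\cos(\pi t)f(2t)\qquad\text{and}\qquad 2\cos(\pi t)f(2t)+2\cos((4N+3)\pi t)$$
are, up to unimodular factors, reciprocal Littlewood polynomials in $e(t)$ of degrees $4N+1$ and $4N+3$. Since $2\sin\pi t\cos\pi t=\sin2\pi t$, both have modulus at least 8 unless $2t\in\mathcal E$. This covers all large degrees. ∎

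## 3. Proof of Proposition 3

### 3.1. Parameters and tools

Let $C_0$ be a large absolute constant, and let $\varepsilon$ be the largest power of 2 not exceeding $(\log N)^{-C_0}$. We write $X\lesssim Y$ if $|X|\le(\log N)^CY$ for large $N$, where $C$ is absolute and **independent of $C_0$**. Any fixed positive power of $\varepsilon$ beats such logarithmic factors once $C_0$ is large. We use this finitely many times, and these uses determine $C_0$.

Put $M=\varepsilon^{-2(k+9)}$ and $R=M^{100}$, where $k$ is the largest integer for which $R^{k+14}\le N$. Since $(k+10)(k+15)\le(k+9)(k+17)$, we have
$$R^{k+14}\le N\le R^{k+17},\qquad(\log R)^2\le200\log(1/\varepsilon)\log N.\tag{1}$$
It therefore suffices to prove Proposition 3 with $W=R^{18}$. Define
$$p=8\lceil\log_2N\rceil+2,\qquad N'=N/p,\qquad q_i=2R^i,$$
$$d_i=\varepsilon^{2i}R/M\quad(0\le i\le k+9),\qquad U_j=(d_jd_{j+1}\cdots d_{j+9})^{1/2}\quad(0\le j\le k).$$
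The numbers $M,R,q_i,d_i$ are powers of 2, and
$$R/M^2\le d_i\le R/M,\qquad R^{4.9}\le U_j\le R^5,\qquad U_{j+1}=\varepsilon^{10}U_j.$$

A *scale* is a power of two $T$ with $1/q_k\le T\le1/4$. There are at most $\log_2N$ scales, and the intervals $I_T=[T,2T)$ partition $[1/q_k,1/2)$. The *level* of $T$ is the index $j\in\{0,\dots,k-1\}$ with $1/q_{j+1}\le T<1/q_j$. Set
$$U(T)=\max_{0\le i\le k}U_i\min(1,q_iT).\tag{2}$$
If $T$ has level $j$, then $U(T)=\max(q_jTU_j,\,U_{j+1})$, and each term of (2) with $i\ne j,j+1$ is at most $\varepsilon^{10}U(T)$. For all scales $T,T'$ we also have
$$R^{4.9}\le U(T)\le R^5,\qquad\min(1,T/T')\,U(T')\le U(T).\tag{3}$$

We use three standard facts.

* *Bernstein's derivative inequality.* If a function $F$ on $\mathbb R$ has spectrum in $[-\tau,\tau]$, then $\|F'\|\le2\pi\tau\|F\|$ in both $L^1(\mathbb R)$ and $L^\infty(\mathbb R)$.
* *The Erdős–Littlewood–Offord inequality* [10]. If at least $n$ of the real numbers $c_i$ have $|c_i|\ge1$, then a random sum $\sum\pm c_i$ lies in any given unit interval with probability $O(n^{-1/2})$.
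* *Summation by parts.* If $w$ is a finite real sequence indexed by consecutive points of a coset of $\mathbb Z$, with total variation $\operatorname{TV}(w)$, then
$$\Big|\sin(\pi y)\sum_\lambda w_\lambda e(\lambda y)\Big|\le\max|w|+\tfrac12\operatorname{TV}(w).\tag{4}$$

We also need a version of the Salem–Zygmund bound.

**Lemma 4.** *Let $Y_1,\dots,Y_n$, with $n\le N$, be independent random functions $[-1,1]\to\mathbb C$, each with finitely many outcomes. Suppose they are $N^3$-Lipschitz and bounded in modulus by a deterministic function $\rho$. Suppose also that $\sum_b\mathbb P(Y_b\not\equiv0)\le V$, where $V\ge1$. Then with probability at least $1-1/N$,*
$$\Big|\sum_b(Y_b-\mathbb EY_b)(y)\Big|\ll\rho(y)\sqrt V\log N+1\quad\text{for all }y.$$

*Proof.* We may assume that $V\le N$ and that $\rho(y)$ is the largest possible value of any $|Y_b(y)|$. Then $\rho$ is $N^3$-Lipschitz. At a fixed $y$ the sum has variance at most $V\rho(y)^2$. By Bernstein's inequality for independent bounded variables, it is $O(\rho(y)\sqrt V\log N)$ with probability at least $1-N^{-10}$. Take a union bound over a grid of spacing $N^{-5}$ and use the Lipschitz bounds. ∎

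### 3.2. The core

For $0\le i\le k+9$ let
$$g_i(y)=2\sum_{n=1}^{d_i}\pm\cos2\pi ny,\qquad\gamma_i(x)=d_i^{-1/2}g_i(q_ix),$$
with signs to be chosen in Lemma 6. The *core* is the even function
$$G(x)=\sum_{j=0}^k\frac{\sin\pi q_jx}{\sin\pi x}\prod_{i=j}^{j+9}g_i(q_ix).$$

**Lemma 5.** *There are signs $c_\lambda=c_{-\lambda}\in\{\pm1\}$, indexed by $\lambda\in\mathbb Z+\frac12$ with $|\lambda|\le N'$, such that $\widetilde G(x)=\sum c_\lambda e(\lambda x)$ satisfies*
$$\sin(\pi x)\big(\widetilde G(x)-G(x)\big)\lesssim R^{9/2}\quad\text{for all }x.$$

*Proof.* The frequencies of the $j$th term of $G$ are $\mu+\sum_{i=j}^{j+9}n_iq_i$, where $\mu\in\mathbb Z+\frac12$, $|\mu|<q_j/2$ and $1\le|n_i|\le d_i$. Since $d_i\le R/M$, these frequencies are distinct, and their moduli lie in $(q_{j+9}/2,\,q_{j+10}/2)$. So $G$ has coefficients in $\{0,\pm1\}$ and frequencies of modulus at most $R^{k+10}\le N'$.

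If we fix $j$, the values $n_{j+1},\dots,n_{j+9}$ and the sign of $n_j$, the frequencies form a run of consecutive half-integers. Hence the half-integers in $(0,N']$ at which $G$ has coefficient 0 form at most $(k+1)R^9+1$ runs. Give each such run, together with its mirror image, an independent random sign. The bound follows from (4) and Lemma 4. ∎

Now fix a scale $T$ of level $j$. On $I_T$ define
$$\alpha=\frac{U_j\sin\pi q_jx}{U(T)},\qquad\alpha^*=\frac{U_{j+1}\sin\pi q_{j+1}x}{U(T)},\qquad h=\alpha\gamma_j+\alpha^*\gamma_{j+10}.$$
Note that $|\alpha|\le2\pi$ and $|\alpha^*|\le1$. Put
$$u_0=h\gamma_{j+1},\qquad u_\nu=\gamma_{j+2\nu}\gamma_{j+2\nu+1}\quad(1\le\nu\le4),\qquad\Pi=u_0u_1u_2u_3u_4.$$
For $1\le\nu\le4$ let $v_\nu$ be the product $\Pi$ with the factor $u_\nu$ omitted. Then
$$\Pi=u_\nu v_\nu,\qquad u_0\Pi^3=v_1v_2v_3v_4.\tag{5}$$

**Lemma 6.** *The signs in the $g_i$ can be chosen so that $\|\gamma_i\|_\infty\lesssim1$ for all $i$, and*
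$$\big|\{x\in I_T:|v_\nu(x)|\le2\varepsilon\}\big|\lesssim\varepsilon^{4/5}T$$
*for all scales $T$ and all $1\le\nu\le4$.*

*Proof.* Choose all signs independently and uniformly. By Lemma 4, the first assertion holds with probability $1-o(1)$.

For every $\theta$, one of $|\cos\theta|$ and $|\cos2\theta|$ is at least $1/2$. Apply this to the disjoint pairs $(n,2n)$ with $n\le d_i/2$ odd. It shows that at least $d_i/4$ of the summands of $g_i(y)$ have modulus at least 1. The Erdős–Littlewood–Offord inequality gives, for all real $x,z$ and all $\eta>0$,
$$\mathbb P(|\gamma_i(x)-z|\le\eta)\ll\eta+d_i^{-1/2}\le\eta+\varepsilon^2.$$
Put $\rho=\max(|\alpha|,|\alpha^*|)\le2\pi$. Conditioning on one of $\gamma_j,\gamma_{j+10}$, we get $\mathbb P(|h(x)|\le\eta)\ll(\eta+\varepsilon^2)/\rho(x)$. Consequently
$$\mathbb E(|\gamma_i(x)|+\varepsilon^2)^{-4/5}\ll1,\qquad\mathbb E(|h(x)|+\varepsilon^2)^{-4/5}\ll\rho(x)^{-4/5}.$$

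The mean of $\rho^{-4/5}$ over $I_T$ is $O(1)$. To see this, suppose first that $U(T)=U_{j+1}$. Then $\rho\ge|\sin\pi q_{j+1}x|$, and $I_T$ consists of whole periods of this function. Otherwise $\rho\ge\sin(\pi q_jx)/(q_jT)$. This is at least 2 if $q_jT\le1/4$. If $q_jT=1/2$, it equals $2\sin\pi q_jx$ with $q_jx$ ranging over $[1/2,1)$.

The function $v_\nu$ is a product of eight independent factors, namely $h$ and seven of the $\gamma_i$. Let $v_\nu^+$ be the same product with each factor $X$ replaced by $|X|+\varepsilon^2$. Then
$$\mathbb E\sum_{T,\nu}\frac1T\int_{I_T}(v_\nu^+)^{-4/5}\ll\log N.$$
By Markov's inequality we can fix signs for which this sum is $O(\log N)$ and the first assertion holds. For these signs $v_\nu^+-|v_\nu|\lesssim\varepsilon^2$. So $|v_\nu|\le2\varepsilon$ implies $v_\nu^+\le3\varepsilon$, and the measure bound follows. ∎

Fix such signs, and fix $\kappa$ with $1\le\kappa\lesssim1$ that bounds $|u_0|,\dots,|u_4|$ on every $I_T$. We have
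$$\sin(\pi x)G(x)=\sum_{i=0}^kU_i\sin(\pi q_ix)\,\gamma_i\cdots\gamma_{i+9}.$$
On $I_T$ the terms $i=j$ and $i=j+1$ add up to $U(T)\Pi$. The remark after (2) bounds the other terms, so
$$\sin(\pi x)G(x)-U(T)\Pi(x)\lesssim\varepsilon^{10}U(T)\qquad(x\in I_T).\tag{6}$$

### 3.3. Cells

In this subsection and the next two, fix a scale $T$ of level $j$ and an index $\nu\in\{1,2,3,4\}$. Let $H=H_T$ be the power of 2 with
$$\varepsilon^{11/4}U(T)^2\le H<2\varepsilon^{11/4}U(T)^2.$$
By (3), $R^9\le H\le R^{10}$. Put
$$\delta=\delta_T=\frac T{R^2H},\qquad\Delta=R^{-(j+2\nu+2)}.$$
Both are powers of 2, and
$$\delta\le R^{-j-11}\le\Delta,\qquad R^2\Delta=R^{-j-2\nu}\le2T/R.$$
A *cell* is a set
$$aR^2\Delta+b\delta+\Delta\{0,1,\dots,R^2-1\}+[0,\delta),$$
where $a,b$ are integers with $aR^2\Delta\in I_T$ and $0\le b<\Delta/\delta$. The cells partition $I_T$ into $H$ translates of a single set. Each has measure $T/H$ and diameter at most $R^2\Delta$.

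**Lemma 7.** *The function $v_\nu$ varies by at most $\varepsilon$ on each cell.*

*Proof.* Let $x,x'$ lie in one cell. If $i\le j+2\nu-1$, then $|q_i(x-x')|\le q_iR^2\Delta\le2/R$. If $j+2\nu+2\le i\le j+10$, then $q_i\Delta\in\mathbb Z$, so $\|q_i(x-x')\|\le q_i\delta\le2/R$.

These two ranges contain every index $i$ for which $\gamma_i$ occurs in $v_\nu$. For such $i$, Bernstein's derivative inequality gives $\gamma_i(x)-\gamma_i(x')\lesssim d_i/R\le1/M$. Each of $\alpha,\alpha^*$ changes by at most $2\pi/R$. Hence $v_\nu(x)-v_\nu(x')\lesssim1/M\le\varepsilon^2$, which suffices. ∎

Call a cell *bad* if $|v_\nu|\le\varepsilon$ somewhere on it, and let $\Omega_{T,\nu}$ be the union of the bad cells. Then
$$|v_\nu|\le2\varepsilon\ \text{ on }\Omega_{T,\nu},\qquad|v_\nu|>\varepsilon\ \text{ on }I_T\setminus\Omega_{T,\nu}.\tag{7}$$
By Lemma 6, the number of bad cells is $\lesssim\varepsilon^{4/5}H$.

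### 3.4. Patches

Write each cell as $c=x_c+c_0$, where $c_0$ is symmetric about 0 up to endpoints. The centres $x_c$ lie in $I_T\cap\frac\delta2\mathbb Z$. For signs $\xi_c$ put
$$S(\lambda)=\sum_{c\text{ bad}}\xi_c\cos2\pi\lambda x_c.$$
This is a trigonometric polynomial in $\lambda\delta/2$ of degree at most $4R^{12}$. By Lemma 4 and Bernstein's derivative inequality, we can choose the signs so that
$$\|S\|_\infty\lesssim\varepsilon^{2/5}H^{1/2},\qquad\|S'\|_\infty\le4\pi T\|S\|_\infty.$$

Let $s=\lceil2\log N\rceil$. Let $\psi$ be the density of a sum of $s$ independent variables, each uniform on $[-1/(2N'),1/(2N')]$. Then $|\widehat\psi(\lambda)|\le(N'/(\pi|\lambda|))^s$. Hence, for any real $\theta$,
$$\int_{|\lambda|>N'}|\widehat\psi|\le1,\qquad\sum_{\lambda\in\mathbb Z+\theta,\ |\lambda|>N'}|\widehat\psi(\lambda)|\le1.\tag{8}$$

Put $\phi=1_{c_0}*\psi$. This function is even, and by (1) it is supported in $[-2T/R,2T/R]$. We claim that
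$$\|\widehat\phi\|_\infty=\widehat\phi(0)=T/H,\qquad\|\widehat\phi\|_1\lesssim1.\tag{9}$$
The first statement is clear. For the second, note that
$$|\widehat{1_{c_0}}(\lambda)|\le\min\Big(\delta,\frac1{|\lambda|}\Big)\Big|\frac{\sin\pi R^2\Delta\lambda}{\sin\pi\Delta\lambda}\Big|.$$
The last factor has mean $O(\log R)$ on each interval of length $1/\Delta$, and $\delta\le\Delta$. So the integral over $|\lambda|\le N'$ is $O(\log R\log N)$. The remaining range is covered by (8).

Set $B_\nu=\kappa(100p)^\nu\varepsilon U(T)$. The *patch* is the real even function
$$E(x)=E_{T,\nu}(x)=\frac{B_\nu}T\sum_{c\text{ bad}}\xi_c\big(\phi(x-x_c)+\phi(x+x_c)\big).$$
Its Fourier transform is $\widehat E=(2B_\nu/T)\widehat\phi S$, which is real. With $\Phi=(2B_\nu/T)\|S\|_\infty\widehat\phi$ we have, pointwise,
$$|\widehat E|\le|\Phi|,\qquad|(\widehat E)'|\le|\Phi'|+4\pi T|\Phi|.\tag{10}$$

Now $B_\nu\varepsilon^{2/5}\lesssim\varepsilon^{7/5}U(T)\le\varepsilon^{1/40}H^{1/2}$. So (9) gives $\|\Phi\|_\infty\lesssim\varepsilon^{1/40}$ and $T\|\Phi\|_1\lesssim\varepsilon^{1/40}H$. Moreover, $\Phi$ has spectrum in $[-2T/R,2T/R]$. Taking $C_0$ large and using Bernstein's derivative inequality, we obtain
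$$\|\Phi\|_\infty\le\frac1{20},\qquad T\|\Phi\|_1\le H,\qquad\|\Phi'\|_\infty\le\frac TR,\qquad\|\Phi'\|_1\le\frac{4\pi H}R\ll R^9.\tag{11}$$

### 3.5. Rounding a patch

**Lemma 8.** *For every real $\theta$ there are signs $\sigma_\lambda\in\{\pm1\}$, indexed by $\lambda\in\mathbb Z+\theta$ with $|\lambda|\le N'$, such that for all real $y$,*
$$\sin(\pi y)\Big(\sum_\lambda\sigma_\lambda e(\lambda y)-\sum_{m\in\mathbb Z}e(m\theta)E(y-m)\Big)\lesssim R^{9/2}+\min\Big(1,\frac{\|y\|}T\Big)\varepsilon^{11/8}U(T).$$

*Proof.* By Poisson summation, the sum over $m$ equals $\sum_{\lambda\in\mathbb Z+\theta}\widehat E(\lambda)e(\lambda y)$. Since $|\widehat E|\le\Phi(0)|\widehat\psi|\le|\widehat\psi|$, the terms with $|\lambda|>N'$ contribute at most 1, by (8). It remains to bound
$$\sin(\pi y)\sum_{|\lambda|\le N'}\big(\sigma_\lambda-\widehat E(\lambda)\big)e(\lambda y).\tag{12}$$
Its modulus is 1-periodic, so we may assume $|y|\le1/2$.

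*Blocks.* Cover $[-N',N']$ by consecutive half-open intervals $J_b$ of length $1/T$. The indices $\lambda$ lying in $J_b$ form the *block* $b$. Put
$$\beta_b=14\sup_{J_b}|\Phi|+\int_{J_b}|\Phi'|.$$
By (10) and (11), on block $b$ we have
$$\max|\widehat E|+\operatorname{TV}(\widehat E)\le\beta_b\le1.\tag{13}$$
Also $\sup_{J_b}|\Phi|\le T\int_{J_b}|\Phi|+\int_{J_b}|\Phi'|$, and the suprema over $J_b$ and $J_{b+1}$ differ by at most $\int_{J_b\cup J_{b+1}}|\Phi'|$. Hence (11) gives
$$\sum_b\beta_b\ll H,\qquad\sum_b|\beta_{b+1}-\beta_b|\ll R^9.$$

*Background signs.* Greedily divide the blocks into $O(R^9)$ consecutive groups, within each of which $(\beta_b)$ has total variation at most 1. Give each group an independent random sign, and let $\omega_b$ be the sign of the group containing $b$. By (4) and Lemma 4, we can fix these signs so that
$$\sin(\pi y)\sum_b\sum_{\lambda\in b}(1-\beta_b)\omega_be(\lambda y)\lesssim R^{9/2}\quad\text{for all }y.\tag{14}$$

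*Sparse changes.* Call a sequence of signs on a block *simple* if it changes sign at most once. Any real sequence $w=(w_1,\dots,w_n)$ can be written as
$$w=\frac{w_1+w_n}2\,\mathbf 1+\sum_{i<n}\frac{w_{i+1}-w_i}2\,\chi_i,$$
where $\chi_i$ equals $-1$ in the first $i$ places and $+1$ afterwards. The set of simple sequences is closed under negation. So by (13), the restriction of $\widehat E$ to block $b$ is $\beta_b$ times a convex combination of simple sequences.

Define $\sigma$ independently on each block. With probability $1-\beta_b$ it is the constant $\omega_b$. With probability $\beta_b$ it is a simple sequence drawn from that convex combination. Then, on block $b$,
$$\mathbb E\sigma_\lambda=(1-\beta_b)\omega_b+\widehat E(\lambda).$$
Let $Y_b(y)=\sin(\pi y)\sum_{\lambda\in b}(\sigma_\lambda-\omega_b)e(\lambda y)$. By (4) and the trivial bound,
$$|Y_b(y)|\le\min(3,\,2\pi\|y\|/T).$$
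Also $\mathbb P(Y_b\not\equiv0)\le\beta_b$. Lemma 4 gives an outcome for which
$$\sum_b(Y_b-\mathbb EY_b)(y)\lesssim\min(1,\|y\|/T)\sqrt H+1\quad\text{for all }y.$$
The expression (12) is this sum plus the left side of (14). Since $\sqrt H\ll\varepsilon^{11/8}U(T)$, the lemma follows. ∎

### 3.6. Assembly

We put the core and the patches on different residue classes modulo $p$. There are at most $p/2-1$ pairs $(T,\nu)$. Assign them distinct residues $r(T,\nu)\in\{1,\dots,p/2-1\}$. For $|n|\le N$ define $a_n$ as follows.

* If $n\equiv p/2\pmod p$, put $a_n=c_{n/p}$, using Lemma 5.
* If $n\equiv r(T,\nu)\pmod p$, put $a_n=a_{-n}=\sigma_{n/p}$, using Lemma 8 for $E_{T,\nu}$ with $\theta=r(T,\nu)/p$.
* On all remaining residue classes put $a_n=1$.

Then $a_n=a_{-n}\in\{\pm1\}$. Let $f(t)=\sum_{|n|\le N}a_ne(nt)$.

Write $pt=l+x$ with $l\in\mathbb Z$ and $|x|\le1/2$. Let
$$\Xi=\bigcup_T\big(\delta_T\mathbb Z\cap[T,2T]\big).$$
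This set has $\lesssim R^{12}$ points. It contains $1/2$ and the boundary points of all cells. Call $t$ *regular* if $|x|\ge1/q_k$ and $\operatorname{dist}(|x|,\Xi)>s/N'$.

The irregular $t$ lie in $p$ arcs of length $R^{-k}/p\le R^{17}/(pN)$, together with $2p|\Xi|$ arcs of length $2s/N$. They can therefore be covered by $R^{18}$ closed arcs of length $1/N$. Let $\mathcal E$ be the union of these arcs.

Let $t$ be regular. Since $f$ is even, we may assume $x>0$, say $x\in I_T$. By regularity, for an integer $m$ and a scale $T'$ we have $E_{T',\nu}(x+m)=0$ unless $m=0$ and $T'=T$. Furthermore,
$$|E_{T,\nu}(x)|=\frac{B_\nu}T\,1_{\Omega_{T,\nu}}(x).$$

We now add up the contributions to $\sin(\pi x)f(t)$. The class $p/2$ contributes $(-1)^l\sin(\pi x)\widetilde G(x)$, to which Lemma 5 and (6) apply. Each constant class contributes at most 1 in modulus. Each pair of classes $\pm r(T',\nu)$ contributes $2\sin(\pi x)\operatorname{Re}\sum_\lambda\sigma_\lambda e(\lambda(l+x))$, to which Lemma 8 applies. Therefore
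$$\sin(\pi x)f(t)=(-1)^lU(T)\Pi(x)+\sum_{\nu=1}^4X_\nu+\mathrm{Err},\tag{15}$$
where
$$X_\nu=2\cos\big(2\pi l\,r(T,\nu)/p\big)\sin(\pi x)E_{T,\nu}(x).$$
By (3), the error satisfies
$$\mathrm{Err}\lesssim R^{9/2}+\varepsilon^{10}U(T)+\sum_{T'}\min(1,T/T')\,\varepsilon^{11/8}U(T')\lesssim\varepsilon^{11/8}U(T).$$

Because $p/2$ is odd, $|\cos(2\pi m/p)|\ge2/p$ for every integer $m$. Also $2T\le\sin\pi x\le2\pi T$. So $X_\nu=0$ if $x\notin\Omega_{T,\nu}$, and
$$8B_\nu/p\le|X_\nu|\le4\pi B_\nu\qquad\text{if }x\in\Omega_{T,\nu}.$$

*Case 1: $x$ lies in no $\Omega_{T,\nu}$.* All the $X_\nu$ vanish. By (5) and (7), $|\Pi(x)|\ge\kappa^{-1/3}\varepsilon^{4/3}$.

*Case 2: $x\in\Omega_{T,\nu}$ for some $\nu$.* Take the largest such $\nu$, and put $B_0=\kappa\varepsilon U(T)$. Then $|X_\nu|\ge800B_{\nu-1}$. The other $X_\mu$ have total modulus at most $26B_{\nu-1}$. By (5) and (7), $|U(T)\Pi(x)|\le2B_0$. So the main terms of (15) add up to at least $B_0\ge\varepsilon U(T)$ in modulus.

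In both cases the sum of the main terms has modulus at least $\kappa^{-1/3}\varepsilon^{4/3}U(T)$. Since $11/8>4/3$, this is more than twice $|\mathrm{Err}|$ when $C_0$ is large. Hence
$$|\sin(\pi x)f(t)|\ge\varepsilon^2U(T)\ge R^4.$$
Finally, $|\sin\pi x|=|\sin\pi pt|\le p|\sin\pi t|$, so $|\sin(\pi t)f(t)|\ge R^4/p\ge10$. This proves Proposition 3, and with it Theorem 1. ∎

## 4. Proof of Theorem 2

The notation in this section is independent of Section 3. Write
$$f=2f_A=\sum_na_ne(nt).$$
Then $a_n=a_{-n}\in\{0,1,2\}$, and at least $N$ of the $a_n$ are nonzero. Suppose that $f$ has at most $d$ sign changes in $\mathbb R/\mathbb Z$, where $d\ge2$, and put
$$L=d^{3/2}\log d.$$
We shall prove that $\log N\ll L^2$, which gives Theorem 2.

As in [8, 16, 3], we first show that the coefficients are piecewise periodic. As in [3], we then average over a period. The gain comes from a much smaller bound for the number of pieces, and from a final step that loses no power of the period.

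We use the solution of Littlewood's $L^1$ conjecture by Konyagin [12] and by McGehee, Pigno and Smith [15], in the following form proved in [15]: *a trigonometric polynomial with $K$ nonzero coefficients, all of modulus at least 1, has $L^1$ norm $\gg\log(K+1)$.*

We also use a bound for step functions. If $\sigma:\mathbb R/\mathbb Z\to[-1,1]$ is a step function with at most $4d$ jumps, then
$$\sum_{|n|\le X}|\widehat\sigma(n)|\ll\sqrt d\,\log X\qquad(X\ge2).\tag{16}$$
Indeed, $\|\sigma(\cdot+h)-\sigma\|_2^2\le16dh$. Parseval's identity with $h=1/(4Y)$ gives $\sum_{Y\le|n|<2Y}|\widehat\sigma(n)|^2\ll d/Y$. Apply Cauchy–Schwarz and sum over dyadic $Y$.

### 4.1. Piecewise periodicity

**Lemma 9.** *There is an integer $P\ge1$ with $\log P\ll d\log d$ such that, with $K=\#\{n:a_n\ne a_{n-P}\}$ and $Q(t)=|1-e(Pt)|^2$,*
$$\log K\ll\|fQ\|_1\ll L.$$

*Proof.* Let $\xi_j$ be the sign changes of $f$, and let $\sigma=\operatorname{sgn}f$. For $n\neq0$,
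$$\widehat\sigma(n)=\frac1{\pi in}\sum_j\pm e(-n\xi_j),$$
with signs independent of $n$. Let $\eta=c_1/d$, where $c_1>0$ is a small absolute constant. Dirichlet's theorem gives $P\le\lceil1/\eta\rceil^d$ with $\|P\xi_j\|\le\eta$ for all $j$. For $|n|>dP$ it follows that
$$|\widehat\sigma(n)-\widehat\sigma(n-P)|\ll\frac{d\eta}{|n|}+\frac{dP}{n^2}.$$

Put $b_n=a_n-a_{n-P}$. This sequence has $K\ge2$ nonzero terms, each of modulus at most 2. Using Parseval's identity, and (16) for the range $|n|\le dP$, we obtain
$$\|fQ\|_1=\int_0^1f\sigma Q=\sum_nb_n\overline{\big(\widehat\sigma(n)-\widehat\sigma(n-P)\big)}\ll\sqrt d\log(dP)+c_1\log K.\tag{17}$$

The coefficients of $fQ$ are the integers $b_n-b_{n+P}$. Since $0\le a_n\le2$, a run of equal nonzero values of $b_n$ along a residue class modulo $P$ has length at most 2. So $fQ$ has at least $K/2$ nonzero coefficients, and $\log K\ll\|fQ\|_1$. If $c_1$ is small enough, the last term of (17) can be absorbed into the left side. ∎

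### 4.2. Local amplitudes

Let $W(t)=(\sin(\pi Pt)/(\pi Pt))^2$. For $0\le l<P$ and $x\in\mathbb R$ define
$$\alpha_l(x)=\frac1P\sum_na_ne(ln/P)\Big(1-\frac{|x-n|}P\Big)_+=\int_{\mathbb R}f(t+l/P)W(t)e(-xt)\,dt,$$
$$m_l=\int_{\mathbb R}|f(t+l/P)|W(t)\,dt>0.$$
Since $a_n\ge0$, we have $|\alpha_l|\le\alpha_0\le2$.

Let $\tau_l$ be the part of the integral $m_l$ coming from $|t|>1/(2P)$. By Lemma 9,
$$\sum_l\tau_l=\int_0^1|f(u)|Q(u)\sum_{\substack{j\in\mathbb Z\\|Pu-j|>1/2}}\frac{du}{4\pi^2(Pu-j)^2}\ll L.\tag{18}$$

Call $l$ *special* if $f$ changes sign at a point of the closed arc $\|t-l/P\|\le1/(2P)$, and *ordinary* otherwise. At most $2d$ values of $l$ are special.

**Lemma 10.** *The sum $m=\sum_{l\ \mathrm{ordinary}}m_l$ satisfies $m\ll L$.*

*Proof.* For ordinary $l$, let $\sigma_l$ be the sign of $f$ on the corresponding arc. Then $m_l\le\sigma_l\alpha_l(0)+2\tau_l$. For special $l$ put $\sigma_l=0$. By (18),
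$$m\le2\sum_{|n|<P}\Big|\frac1P\sum_l\sigma_le(ln/P)\Big|+O(L).$$
Let $\sigma$ now denote the step function equal to $\sigma_l$ on the $l$th arc. It has at most $4d$ jumps. The inner average above is $P$-periodic in $n$, and for $|n|\le P/2$ its modulus is at most $\frac\pi2|\widehat\sigma(-n)|$. So (16) gives $m\ll\sqrt d\log(2P)+L\ll L$. ∎

Let $\mathcal Hg(y)=\mathrm{p.v.}\int g(x)\,dx/(y-x)$ be the Hilbert transform. If $g=\widehat h$ with $h\in L^1(\mathbb R)$, then
$$\mathcal Hg(y)=\pi i\int h(t)\operatorname{sgn}(t)e(-yt)\,dt,\qquad\text{so}\quad\|\mathcal Hg\|_\infty\le\pi\|h\|_1.\tag{19}$$

**Lemma 11.** *We have $\|\mathcal H\alpha_0\|_\infty\ll L$.*

*Proof.* We use (19) with $h=fW$. Fix a smooth even function $\chi$ that equals 1 on $[-1,1]$, vanishes outside $[-2,2]$, and is nonincreasing on $[0,\infty)$. Put $\chi_j(t)=\chi(2^jt)$ and $\psi_j=\chi_j-\chi_{j+1}$. Then $\psi_j\ge0$, and $\psi_j$ is supported where $2^{-j-1}\le|t|\le2^{1-j}$.

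Since $\|\widehat h\|_\infty\le2$, we have $|\int h\varphi|\le2\|\widehat\varphi\|_1$ for every test function $\varphi$. The norm $\|\widehat\varphi\|_1$ is invariant under dilation and modulation of $\varphi$. Hence, uniformly in $j$ and $y$,
$$\Big|\int h\chi_j\Big|\ll1,\qquad\Big|\int h(t)\psi_j(t)\operatorname{sgn}(t)e(-yt)\,dt\Big|\ll1.\tag{20}$$

Let $j_0\ge1$ be the largest integer with $2^{-j_0}\ge1/(2P)$. Insert into (19) the partition
$$1=(1-\chi_{j_0})+\sum_{j\ge j_0}\psi_j\qquad(t\ne0).$$
By (18), the first term contributes $O(L)$.

There are $O(d)$ indices $j\ge j_0$ for which $[2^{-j-1},2^{1-j}]$ contains a sign change of $f$. By (20), they contribute $O(d)$ in total.

The other indices form $O(d)$ runs. Since $h$ is even, it has one sign on the support of $\sum_{j_1\le j\le j_2}\psi_j$ whenever $j_1,\dots,j_2$ lie in one run. Therefore
$$\int|h|\sum_{j_1\le j\le j_2}\psi_j=\Big|\int h(\chi_{j_1}-\chi_{j_2+1})\Big|\ll1.$$
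For the infinite run, let $j_2\to\infty$. So these indices also contribute $O(d)$. ∎

Now define the nonnegative Lipschitz function
$$\Theta(x)=2d\,\alpha_0(x)+m\sum_{l\text{ ordinary}}\frac{|\alpha_l(x)|^2}{m_l}.$$
Each $|\alpha_l|^2$ is the Fourier transform of a function of $L^1$ norm at most $m_l^2$. By (19) and Lemmas 10 and 11,
$$\|\mathcal H\Theta\|_\infty\ll dL+m^2\ll L^2.\tag{21}$$

Suppose that $a_n\ne0$ and $|x-n|\le P/2$. Then
$$\sum_l\alpha_l(x)e(-ln/P)=\sum_{n'\equiv n\ (\mathrm{mod}\ P)}a_{n'}\Big(1-\frac{|x-n'|}P\Big)_+\ge\frac12.$$
So either $2d\alpha_0(x)\ge1/4$ or $\sum_{l\text{ ordinary}}|\alpha_l(x)|\ge1/4$. Using Cauchy–Schwarz in the second case, we get
$$\Theta(x)\ge1/16\qquad\text{whenever }a_n\ne0\text{ and }|x-n|\le P/2.\tag{22}$$

### 4.3. Conclusion

Write $E=\bigcup_{a_n\ne0}[n-P,n+P]$ as a disjoint union of closed intervals $[u_i,v_i]$. Then $|E|\ge N$, and $\Theta$ vanishes outside the interior of $E$.

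Let $E_0$ be the set of points of $E$ at distance more than $P/2$ from the support of $(a_n)$. A bounded gap in that support meets $E_0$ only if its length exceeds $P$. Such a gap begins at an $n$ with $a_n\ne0=a_{n+P}$, so there are at most $K$ of them. Each contributes at most $P$ to $|E_0|$, and the two unbounded gaps contribute $P$ in total. Hence $|E_0|\le2PK$.

If $|E|\le2PK$, then $\log N\ll L$ by Lemma 9, and we are done. So assume $|E|>2PK$.

Consider the rational function
$$w(x)=1-\prod_i\frac{x-u_i}{x-v_i}=\sum_i\frac{\mu_i}{v_i-x},\qquad\mu_i=(v_i-u_i)\prod_{j\ne i}\frac{v_i-u_j}{v_i-v_j}>0.$$
Expanding at infinity shows that $\sum\mu_i=|E|$. We have $w<1$ outside $E$, and $w$ increases from 1 to $\infty$ on each $[u_i,v_i)$.

For $\lambda\ge1$, the equation $w=\lambda$ therefore has one root $r_i$ in each $[u_i,v_i)$. These are all the roots of the polynomial $\prod(x-u_i)+(\lambda-1)\prod(x-v_i)$. Computing their sum gives Boole's classical identity [7]:
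$$|\{w>\lambda\}|=\sum_i(v_i-r_i)=|E|/\lambda.$$
By (22),
$$\int\Theta w\ge\frac1{16}\int_{E\setminus E_0}w\ge\frac1{16}\int_1^{|E|/(2PK)}\Big(\frac{|E|}\lambda-2PK\Big)d\lambda\ge\frac{|E|}{16}\Big(\log\frac{|E|}{2PK}-1\Big).$$
The integral on the left converges because $\Theta$ is Lipschitz and vanishes at each $v_i$. On the other hand, (21) gives
$$\int\Theta w=\sum_i\mu_i\,\mathcal H\Theta(v_i)\ll|E|L^2.$$
Comparing the two bounds and using Lemma 9,
$$\log N\le\log|E|\ll L^2+\log(2PK)\ll d^3(\log d)^2.$$
This proves Theorem 2. ∎
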